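\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\mH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fin}{\mathcal{FIN}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{corollary}[Thm]{Corollary}
\newtheorem{example}[Thm]{Example}
\newcommand{\fact}[1]{\medskip\noindent{\bf Fact #1:}}

\begin{document}

\title{Higher algebraic $K$-theory of right-angled reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a word hyperbolic right-angled Coxeter group. We compute
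$K_n(\Z\Gamma)$ integrally, in terms of the $K$-theory of $\Z$, for all large $n$.
For the reflection group of a compact right-angled polyhedron in $\mH^3$ the
formula holds for all $n\geq 12$. The main ingredient is an explicit calculation,
for every $r$, of $K_n(\Z[C_2^r])$ when $n\geq 2r+2\lfloor\log_2n\rfloor$ and of
the Bass Nil-groups $NK_n(\Z[C_2^r])$ when $n\geq 2r+3$. It rests on showing that
the cross-effects of $\TC(\Z[C_2^r])$ fit together into an Adams resolution.
\end{abstract}

\maketitle

\section{Introduction}

Many questions about manifolds with fundamental group $\Gamma$ lead to the algebraic
$K$-groups of $\Z\Gamma$. The groups in degrees at most one contain the finiteness
obstruction and Whitehead torsion, while those in higher degrees enter the study of
pseudoisotopies and homeomorphism groups. The Farrell--Jones isomorphism conjecture
expresses all of them through the $K$-theory of the finite subgroups of $\Gamma$
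and the associated Nil-groups. An explicit computation needs both of these inputs.

Lafont, Magurn and Ortiz \cite{LMO} carried out this program in degrees $n\leq1$ for
the reflection groups of finite volume polyhedra in $\mH^3$, with certain class
groups and Nil-groups left unevaluated. Kasprowski, Li and L\"uck \cite{KLL} treated
right-angled Coxeter groups in low degrees, rationally, and over rings containing
$1/2$. Integrally and in higher degrees the two inputs have been missing, even for
the elementary abelian groups $C_2^r$. For $r=1$, a pullback square due to
Krause--Nikolaus and Land--Tamme \cite{LT}, together with a calculation of
Bay\i nd\i r--Moulinos \cite{BM}, places $K_*(\Z[C_2])$ in a long exact sequence with
known terms. Weibel \cite{We} computed Nil-groups of $C_2$ and $C_2^2$ in low degrees.
Chinburg, Pappas and Taylor \cite{CPT} recently proved that $NK_n(\Z G)$ has finite
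exponent for every finite $G$. It is therefore a countable sum of copies of a finite
group, which they do not identify. For $r\geq2$ we know of no earlier determination
of $K_n(\Z[C_2^r])$ or $NK_n(\Z[C_2^r])$ in any degree $n\geq3$.

In this paper we determine both, for every $r$ and all large $n$, and apply the result
to reflection groups. For $n\geq2$ put
\[
e(n)=\lfloor\log_2n\rfloor,\qquad
\cN_n=\bigoplus_\infty\big(\Z/2\oplus\Z/4\oplus\dots\oplus\Z/2^{e(n)}\big),
\]
the sum being countably infinite. Let $K_n(\Z,2\Z)$ be the $n$-th homotopy group of
the fiber of $K(\Z)\to K(\F_2)$. For $n\geq1$ it agrees with $K_n(\Z)$ at the prime $2$.

Section 2 collects background material. The sign character links the cross-effects of
$K(\Z[C_2^r])$ into a tower over $K(\Z)$, and in Section 3 we compute the layers of
this tower. Section 4 contains the main new idea. We show that, on topological cyclic
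homology, the tower is an Adams resolution from its second stage on (Theorem
\ref{adams}), and we deduce a vanishing line (Theorem \ref{vanish}). This settles the
differentials and the extension problems together. Sections 5 and 6 draw the
consequences:
\begin{itemize}
\item for $r\geq1$ and $n\geq2r+3$ we have $NK_n(\Z[C_2^r])\cong\cN_n$, independently
of $r$ (Theorem \ref{nil});
\item for $n\geq2r+2e(n)$ we have
\[
K_n(\Z[C_2^r])\cong K_n(\Z)\oplus\big(K_n(\Z,2\Z)\oplus U_n\big)^{2^r-1}
\oplus(\Z/2)^{a(n,r)},
\]
where $U_n$ is an explicit finite $2$-group and $a(n,r)$ is a coefficient of an
explicit rational function (Theorem \ref{finite});
\item the same range of degrees is computed for word hyperbolic right-angled Coxeter
groups (Theorem \ref{coxeter}). In particular, if $P\subset\mH^3$ is a compact
right-angled polyhedron with $f$ faces and $n\geq12$, then
\[
K_n(\Z\Gamma_P)\cong K_n(\Z)\oplus K_n(\Z,2\Z)^{6f-10}\oplus\cN_n .
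\]
\end{itemize}
For each group, finitely many positive degrees lie below the stated range, and we do
not compute those. Some restriction is necessary: $NK_0$ and $NK_1$ vanish for
$\Z[C_2]$ but not for $\Z[C_2^2]$ \cite{We}. The Appendix (Section 7) works out the
Klein four group and the reflection groups of right-angled polytopes.

\section{Background material: Coxeter groups, trace methods, and the FJIC}

Throughout, $H_*$ is mod $2$ homology, $\T$ is the circle group, and an undecorated
$\otimes$ of spectra is the smash product. We identify an abelian group with its
Eilenberg--Mac\,Lane spectrum. The letter $R$ stands for $\Z$ or $\Z[y]$, and
$\delta$ is $0$ or $1$ accordingly.

\subsection{Right-angled reflection groups}
A finite graph defines a right-angled Coxeter group $\Gamma$. It is generated by one
involution for each vertex, and two generators commute when their vertices are
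adjacent. A clique $\sigma$ (possibly empty) generates a subgroup
$\Gamma_\sigma\cong C_2^{|\sigma|}$. Every finite subgroup is conjugate into some
$\Gamma_\sigma$, and the Davis complex, which is the homotopy colimit of the orbits
$\Gamma/\Gamma_\sigma$ over the poset of cliques, is a model for $E_{\fin}\Gamma$.
If $P$ is a compact right-angled hyperbolic polytope, then its reflection group
$\Gamma_P$ is word hyperbolic, and the cliques correspond to the nonempty faces of $P$ of all
dimensions, $P$ included. See \cite{Da}.

\subsection{Cross-effects and the Rim square}
Let $\cE$ be one of the localizing invariants $K$, $\THH$, $\TC$. For a ring spectrum
$A$, let $\cE^{(k)}(A)$ be the total fiber of the cube $I\mapsto\cE(A[C_2^I])$,
$I\subset\{1,\dots,k\}$, whose maps are induced by the projections. As the projections
are split, we have
\begin{equation}\label{split}
\cE(A[C_2^\sigma])\simeq\bigoplus_{\tau\subset\sigma}\cE^{(|\tau|)}(A),
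\end{equation}
naturally for inclusions of finite sets $\sigma$. The sign character of the last
factor induces a map $\kappa\colon\cE^{(k+1)}(R)\to\cE^{(k)}(R)$.

The two characters of $C_2$ identify $\Z[C_2]$ with $\Z\times_{\F_2}\Z$. By
\cite[Theorem F and the discussion following it]{LT}, the corner $\F_2$ of this square
can be replaced by a $\Z$-algebra $D$ so that every localizing invariant of $\Z$-linear
categories sends the square to a pullback. As a ring spectrum,
$D\simeq\tau_{\geq0}\Z^{tC_2}\simeq\F_2[u]$, the free associative $\F_2$-algebra on a
class of degree $2$. Put $D_R=D\otimes_\Z R$, which is $(R/2)[u]$ as a ring spectrum.
Applying this to the invariants $\cE(-\otimes_\Z R[C_2^I])$ gives fiber sequences
\begin{equation}\label{tower}
\cE^{(k+1)}(R)\xrightarrow{\ \kappa\ }\cE^{(k)}(R)\longrightarrow\cE^{(k)}(D_R),
\qquad k\geq0,
\end{equation}
natural in $R$ and compatible with the cyclotomic trace. We write
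\[
F_k(R)=\fib\big(\kappa^k\colon K^{(k)}(R)\to K(R)\big).
\]
Thus $F_0(R)=0$, and the cofiber of $F_{k+1}(R)\to F_k(R)$ is $K^{(k)}(D_R)$.

\subsection{Trace methods}
Cyclotomic spectra are $2$-typical and bounded below, and $\TC$ is $2$-completed. For
$2$-complete $M$, the spectrum $\TC(M)$ is the fiber of
$\varphi-\can\colon M^{h\T}\to M^{t\T}$, and $\can$ has fiber $\Sigma M_{h\T}$ \cite{NS}.
We use the following results.

\begin{enumerate}
\item[(A)] \cite[Section IV.4]{NS} $\THH(\F_2)$ is a cyclotomic algebra over $\Z$ with
its trivial cyclotomic structure. Its homotopy is $\F_2[\mu]$ with $|\mu|=2$, and
$\varphi\colon\THH(\F_2)\to\THH(\F_2)^{tC_2}$ inverts $\mu$, so its fiber lies in degrees
$\leq-3$. The $\T$-homotopy fixed points and Tate construction have homotopy
$\Z_2[\mu,\theta]/(\mu\theta-2)$ and $\Z_2[\theta^{\pm1}]$, with $|\theta|=-2$. The
$C_d$-Tate construction has homotopy $(\Z_2/d)[\theta^{\pm1}]$.

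\item[(B)] \cite[Section 2]{CMM} $\TC/2$ commutes with colimits of connective cyclotomic
spectra.

\item[(C)] \cite[Theorem 7.0.0.2]{DGM} For a map of connective ring spectra which is
onto on $\pi_0$ with nilpotent kernel, relative $K$-theory agrees with relative
integral $\TC$. For $\F_2$-algebras the latter is $2$-complete.

\item[(D)] The homotopy of $\TC(R/2)/2$ lies in degrees $\leq\delta$ \cite{GH}. So does
that of the fiber of $\TC(R)/2\to L_{K(1)}\TC(R)/2$. The second statement is
\cite[Theorem 1.4]{Ma} for $\mathrm{TR}$, and passes to $\TC=\fib(1-F)$.

\item[(E)] After $2$-completion, $K(\Z)$ is B\"okstedt's spectrum $JK(\Z)$, the fiber of
the composite of $\psi^3-1\colon ko\to bspin$ with complexification
$bspin\to bsu=\Sigma^4ku$ \cite{RW}, \cite{Ro}.
\end{enumerate}

Complexification is multiplication by $2$ on $\pi_4$, and $H^*(\Sigma^4ku)$ is generated
over the Steenrod algebra by its bottom class. So the composite in (E) is zero in mod $2$
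cohomology, and there is an exact sequence
\begin{equation}\label{HK}
0\to H_*(\Sigma^3ku)\to H_*K(\Z)\to H_*(ko)\to0 .
\end{equation}

By (B) we have $H_*\TC(M)=\pi_*\TC(\F_2\otimes M)$. We define
\[
\Phi(M)=\ker\big(H_*\TC(M)\to\pi_*(\F_2\otimes M)^{h\T}\big).
\]
Equivalently, $\Phi(M)$ is the image of $\pi_{*+1}(\F_2\otimes M)^{t\T}$ in $H_*\TC(M)$.
It vanishes if $\varphi-\can$ is onto on homotopy for $\F_2\otimes M$. By (B), and by
projecting to the summands, $\Phi$ commutes with direct sums of connective objects.

\subsection{The splitting formula}
Word hyperbolic groups satisfy the Farrell--Jones isomorphism conjecture in all degrees
\cite{BLR}. By \cite[Theorem 1.4]{LR}, for such a group
\begin{equation}\label{FJ}
K_n(\Z\Gamma)\cong H_n^\Gamma(E_{\fin}\Gamma;\mathbf K_\Z)\oplus
\bigoplus_VH_n^V(E_{\fin}V\to*;\mathbf K_\Z),
\end{equation}
where $V$ runs over the conjugacy classes of maximal infinite virtually cyclic subgroups.
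For $G$ finite, the term belonging to $V=G\times\Z$ is $NK_n(\Z G)^2$ by the
Bass--Heller--Swan formula. The term belonging to $V=G\times D_\infty$ is $NK_n(\Z G)$
\cite{DKR}, \cite{DQR}.

\section{Algebraic $K$-theory of the layers}

For $k\geq1$ put $Y^k=\THH^{(k)}(D_R)$, and define $Y^0$ by the splitting
$\THH(D_R)=\THH(R/2)\oplus Y^0$. By (C) and homotopy invariance for $\F_2$,
\begin{equation}\label{KTC}
K^{(k)}(D_R)\simeq\TC(Y^k)\quad(k\geq1),\qquad K(D_R)\simeq K(\F_2)\oplus\TC(Y^0).
\end{equation}
For $n$ even put
\[
W_n=\bigoplus_{m\text{ odd},\ m\leq n/2}\Z/2^{\lfloor\log_2(n/m)\rfloor},
\]
the additive group of big Witt vectors of $\F_2$ of length $n/2$. For $n$ odd put $W_n=0$.
Define also
\begin{equation}\label{Pk}
P_k(z)=\frac{z}{(1+z)(1-z^2)}\left[\frac{1+z^3}{1-z^2}\Big(\frac{1+z}{1-z}\Big)^k
-\frac{1+z^5}{1-z^4}\Big(\frac{z}{1-z}\Big)^k\right].
\end{equation}
Note that $P_0=z^3/((1-z^2)(1-z^4))$, whose coefficient of $z^{n+1}$ is the number of cyclic
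summands of $W_n$.

\begin{Thm}\label{layers}
The spectra $Y^k$ have the following properties.
\begin{enumerate}
\item $\Phi(Y^k)=0$ and $\Phi(Y^k/2)=0$ for all $k\geq0$.
\item $\pi_{n+1}\TC(Y^0)=0$ for $n<2$. For $n\geq2$ this group is $W_n$ if $R=\Z$, and is
the sum of $W_n$ and a complement isomorphic to $\cN_n$ if $R=\Z[y]$.
\item For $k\geq1$ the groups $\pi_*\TC(Y^k)$ are killed by $2$. If $R=\Z$, their
Poincar\'e series is $P_k(z)$.
\end{enumerate}
\end{Thm}

Part (2) for $R=\Z$ is the theorem of \cite{BM}. The proof uses weight decompositions in
the manner of Hesselholt--Madsen \cite{HM} and Speirs \cite{Sp}; compare also \cite{AGHL}.

\begin{proof}
We have $\F_2[C_2]=\F_2[x]/(x^2)$, where $x$ generates the augmentation ideal. So, as a ring
spectrum, $D_R[C_2^k]$ is the $\F_2$-algebra of a pointed monoid. This monoid is the smash
product of the free monoid on $y$ (omitted if $R=\Z$), the free monoid $\bigvee_mS^{2m}$ on
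$u$, and $k$ copies of $\{0,1,x\}$. Its cyclic bar construction splits over weights
$w=(l,m,m_1,\dots,m_k)$ into finite $\T$-complexes
\[
Z(w)=Z_y(l)\wedge Z_u(m)\wedge Z_x(m_1)\wedge\dots\wedge Z_x(m_k),
\]
with $Z(2w)^{C_2}\cong Z(w)$. Put $Y(w)=\THH(\F_2)\otimes Z(w)$. Then $Y^k$ is the sum of the
$Y(w)$ with all $m_i\geq1$ if $k\geq1$, and with $m\geq1$ if $k=0$. We consider only these weights.

Each factor is $S^0$ in weight zero. In positive weight, $Z_y(l)\simeq(\T/C_l)_+$ and
$Z_u(m)=\T_+\wedge_{C_m}(S^2)^{\wedge m}$, so that
$\Z\otimes Z_u(m)\simeq\Sigma^{2m}\Z\otimes(\T/C_m)_+$. The space $Z_x(m)$ has one cell in each
of the dimensions $m-1$ and $m$. For $m$ even its reduced integral homology is $\Z/2$ in degree
$m-1$. For $m$ odd it is $\Z$ in degrees $m-1$ and $m$, and Connes' operator is multiplication
by $m$ \cite{HM}. In particular $Z(w)$ is built from cells of dimensions between
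\[
b(w)=2m+\sum_i(m_i-1)\qquad\text{and}\qquad h(w)=2m+2+\sum_im_i .
\]
Call $w$ \emph{primitive} if one of its coordinates is odd.

\fact{1} If $w$ is primitive, then $Y(w)\simeq\T_+\otimes Y'$ for a spectrum $Y'$. Hence
$Y(w)^{t\T}=0$ and $Y(w)^{h\T}\simeq\Sigma Y'$. If $k\geq1$ and $w$ is not primitive, then
$Y(w)$ is a finite sum of shifts of $\THH(\F_2)/2$, as a spectrum with $\T$-action.
\medskip

By (A) we may first tensor $Z(w)$ with $\Z_{(2)}$. A factor of odd weight then becomes a shift of
$\Z_{(2)}\otimes\T_+$, which gives the first claim. A factor $Z_x$ of even weight becomes a shift of
$\Z/2$, on which $\T$ can only act trivially. For $d$ even, $\Z/2\otimes(\T/C_d)_+$ is the fiber of
the map $\Z/2\to\Sigma^2\Z/2$ given by $d$ times the generator of $H^2(B\T)$, so it splits. This
gives the second claim.

\fact{2} On $\pi_n$, the map $\varphi\colon Y(w)^{h\T}\to Y(2w)^{t\T}$ is bijective for
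$n\geq h(w)-1$, and the map $\can\colon Y(w)^{h\T}\to Y(w)^{t\T}$ is bijective for $n\leq b(w)$. Both
integrally and mod $2$, $\varphi$ is onto for $n\geq h(w)$ and $\can$ is onto for $n\leq b(w)+1$.
\medskip

Free $C_2$-cells do not contribute to the Tate construction, so
$Y(2w)^{tC_2}\simeq\THH(\F_2)^{tC_2}\otimes Z(w)$. Under this equivalence the Frobenius is that of
$\THH(\F_2)$ tensored with $Z(w)$. By (A) its fiber lies in degrees $\leq h(w)-3$, and this persists
after taking $\T$-homotopy fixed points. The fiber of $\can$ lies in degrees $\geq b(w)+1$. Fact 2
follows.

For primitive $w$, put $Y_w=\bigoplus_{j\geq0}Y(2^jw)$. Then $Y^k=\bigoplus_wY_w$ as a cyclotomic
spectrum. Since $b(2^jw)\to\infty$, the spectra $Y_w^{h\T}$ and $Y_w^{t\T}$ are the products of those
of the summands.

\fact{3} For $Y_w$ and for $Y_w/2$, the map $\varphi-\can$ is onto on homotopy.
\medskip

Fix $n$, and let $j_0\geq0$ be least with $n<h(2^{j_0}w)$. Every weight $v$ satisfies
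$h(v)\leq b(2v)+2$, so $n\leq b(2^jw)+1$ for $j>j_0$. By Fact 2, $\can$ is onto the $j$-th Tate factor for
$j>j_0$, and $\varphi$ is onto it for $1\leq j\leq j_0$. The factor with $j=0$ is zero. Given a family
$(v_j)$, we solve $\varphi(x_{j-1})-\can(x_j)=v_j$ by setting $x_{j_0}=0$, choosing the $x_j$ with $j>j_0$
in increasing order, and choosing those with $j<j_0$ in decreasing order.

\medskip
We can now prove (1). The $\Z$-modules $\F_2\otimes\Z$ and $\F_2\otimes\Z/2$ are sums of shifts of $\Z/2$,
with finitely many in each degree. By (A), $Y_w$ is a cyclotomic $\Z$-module. Hence $\F_2\otimes Y_w$ and
$\F_2\otimes Y_w/2$ are locally finite sums of shifts of $Y_w/2$. Fact 3 shows that $\Phi$ vanishes on $Y_w$
and $Y_w/2$, and (1) follows by taking sums.

By (B), $\TC(Y^k)$ is the $2$-completion of $\bigoplus_w\TC(Y_w)$. We will see that each homotopy group of this
sum has bounded exponent, so that the completion has no effect. By Fact 3, $\pi_*\TC(Y_w)$ is the kernel of
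$\varphi-\can$.

For (2), let $k=0$ and let $w=(l,m)$ be primitive. Let $s$ be the number of $j\geq0$ with $2^{j+1}m\leq n$. In
degree $n+1$, Fact 2 says that $\varphi$ is bijective on the factors with $j<s$, and $\can$ is bijective on those
with $j\geq s$. So the kernel is zero if $s=0$, and otherwise is
\[
\pi_{n+1}Y(2^{s-1}w)^{h\T}\cong\pi_{n+1}Y(2^sw)^{t\T},\qquad s=\lfloor\log_2(n/m)\rfloor .
\]
If $l=0$, then $m$ is odd and $Y(2^sw)^{t\T}$ is an odd suspension of $\THH(\F_2)^{tC_{2^sm}}$. We get $\Z/2^s$
for $n$ even and $0$ for $n$ odd, and the sum over $m$ is $W_n$. If $l>0$, we use that $\T/C_d\times\T/C_{d'}$ is the
product of $\T/C_{\gcd(d,d')}$ and a circle with trivial action. This gives $\Z/2^s$ for both parities of $n$. We
always have $s\leq e(n)$. Taking $m$ a power of $2$ and $l$ odd, we see that each $s$ between $1$ and $e(n)$ occurs
infinitely often. This proves (2).

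For (3), let $k\geq1$. By Fact 1 and (A), every $\pi_*Y(w)^{h\T}$ is killed by $2$, hence so is $\pi_*\TC(Y_w)$. Now let
$R=\Z$ and fix $n$. The weights with $b(w)\geq n$ are closed under doubling, and $\varphi-\can$ is bijective on $\pi_n$
of the corresponding product. Only finitely many weights remain, so
\[
\dim\pi_n\TC(Y^k)=\sum_w\big(\dim\pi_nY(w)^{h\T}-\dim\pi_nY(w)^{t\T}\big),
\]
the sum being over all weights. The rings $\F_2[\mu,\theta]/(\mu\theta)$ and $\F_2[\theta^{\pm1}]$ have the same
dimension in each degree, so by Fact 1 the non-primitive weights contribute zero. A primitive weight contributes
$z/(1+z)$ times the Poincar\'e series of $\pi_*Y(w)=\F_2[\mu]\otimes\tilde H_*Z(w)$. Summed over all weights, the series
of the factors $Z_u$ and $Z_x$ are $(1+z^3)/(1-z^2)$ and $(1+z)/(1-z)$. Summed over even weights, they are
$(1+z^5)/(1-z^4)$ and $z/(1-z)$. This gives \eqref{Pk}.
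\end{proof}

\section{Analysis of the tower}

\subsection{An Adams resolution}
Put $T_k=\THH^{(k)}(R)$, and let $L_k=\THH^{(k)}(D_R)$ be the cofiber of $\kappa\colon T_{k+1}\to T_k$. Thus
$L_k=Y^k$ for $k\geq1$.

\begin{Thm}\label{adams}
For $k\geq0$, the image of $\kappa_*\colon H_*\TC(T_{k+1})\to H_*\TC(T_k)$ lies in $\Phi(T_k)$, and the
connecting map sends $\Phi(L_k)$ onto $\Phi(T_{k+1})$. The same holds for the spectra $T_k/2$ and $L_k/2$. In both
cases $\kappa_*=0$ for $k\geq2$. In particular
\[
\TC^{(2)}(R)\leftarrow\TC^{(3)}(R)\leftarrow\TC^{(4)}(R)\leftarrow\cdots
\]
is a mod $2$ Adams resolution.
\end{Thm}

\begin{proof}
Let $X$ be the fiber of the augmentation $\THH(\bS[C_2])\to\bS$, so that $T_k=\THH(R)\otimes X^{\otimes k}$. The sign
character is defined over the sphere: the $J$-homomorphism $O(1)\to GL_1(\bS)$ gives a map of ring spectra
$\epsilon\colon\bS[C_2]\to\bS$ lifting it. So $\kappa$ is the identity of $T_k$ tensored with the restriction of
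$\THH(\epsilon)$ to $X$. In particular it is a map of cyclotomic $\THH(\Z)$-modules.

As a map of spectra with $\T$-action, $\F_2\otimes\THH(\epsilon)$ is the map induced by $\F_2\otimes\epsilon$ on
Hochschild homology over $\F_2$. But $\F_2\otimes\epsilon\colon\F_2[C_2]\to\F_2$ is the augmentation. Hence
$\F_2\otimes\kappa$ is null as a map of spectra with $\T$-action, though not necessarily as a cyclotomic map.

It follows that $\F_2\otimes\kappa$ is zero on homotopy fixed points, which gives the first assertion. It also follows
that the connecting map $\pi_{*+1}(\F_2\otimes L_k)^{t\T}\to\pi_*(\F_2\otimes T_{k+1})^{t\T}$ is onto, which gives the second.
Both arguments apply mod $2$.

For $k\geq2$ we have $\Phi(L_{k-1})=0$ by Theorem \ref{layers}(1), so $\Phi(T_k)=0$ and $\kappa_*=0$, and likewise mod $2$.
Finally, for $k\geq1$ the cofiber $\TC(L_k)$ is a $\Z$-module whose homotopy is killed by $2$, so it is a sum of shifts of
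$\F_2$.
\end{proof}

\subsection{A vanishing line}
The first two stages of the tower are not part of the Adams resolution. We show that the resulting error is no larger than
the Adams chart of $ko$.

\begin{Thm}\label{vanish}
For $k\geq1$ and $n\geq2k+4+\delta$, the map $F_{k+1}(R)/2\to F_k(R)/2$ is zero on $\pi_n$.
\end{Thm}

\begin{proof}
Let $\cA_*$ be the dual Steenrod algebra, and write $\Ext^{s,t}(M)=\Ext^{s,t}_{\cA_*}(\F_2,M)$. Let $\Lambda=H_*K(\Z)$. By
\eqref{HK}, the image of the ring map $\Lambda\to\cA_*$ is $\Lambda_0=H_*(ko)=\cA_*\square_{A(1)_*}\F_2$. By a \emph{module} we
mean a bounded below $\Lambda$-module in $\cA_*$-comodules. Since $\cA_*$ is free over $\Lambda_0$, the functor
$V\mapsto\cA_*\square_{A(1)_*}V$ is an equivalence from $A(1)_*$-comodules to $\Lambda_0$-modules in $\cA_*$-comodules \cite{Ta}.

Say that a module has \emph{width at most $d$} if it has a finite filtration whose quotients are $\Lambda_0$-modules
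$\cA_*\square_{A(1)_*}V$ with $V$ zero above degree $d$.

\fact{1} The modules of width at most $d$ are closed under submodules, quotients and extensions. For such a module,
$\Ext^{s,t}=0$ when $t-s>2s+d$.
\medskip

The closure properties follow from the equivalence of categories. For the second claim, use change of rings and filter $V$
by degree. This reduces us to $\Ext^{s,t}_{A(1)_*}(\F_2,\F_2)$, the Adams chart of $ko$, which vanishes for $t-s>2s$.

\fact{2} Let $M$ be a bounded below $K(\Z)$-module whose homotopy groups are killed by a power of $2$ and vanish above degree
$d$. Then $H_*M$ has width at most $d+6$.
\medskip

Refining the Postnikov tower, we reduce to $M=\Sigma^j\pi$ with $j\leq d$ and $\pi$ an $\F_2$-vector space. Then
$H_*M=\Sigma^j\cA_*\otimes\pi$ corresponds to $V=\Sigma^jA(1)_*\otimes\pi$, and $A(1)_*$ has top degree $6$.

Now put $G_j=\TC(T_j/2)$ and $E^j=\TC(L_j/2)$. We regard $E^j$ as a $K(\Z)$-module by viewing it as the cofiber of
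$G_{j+1}\to G_j$. Let $I_j$ be the image of $H_*G_{j+1}\to H_*G_j$ for $j\geq0$, and put $I_{-1}=H_*G_0$.

\fact{3} The modules $I_{-1}$ and $I_0$ have width at most $6+\delta$, the module $I_1$ has width at most $5+\delta$, and
$I_j=0$ for $j\geq2$.
\medskip

The last claim is in Theorem \ref{adams}. Let $C$ be the cofiber of Adams' self-map $\Sigma^8\bS/2\to\bS/2$, shifted so that its
top cell has dimension $0$. Smashing with $C$ kills $K(1)$-local spectra. So by (D), $C\otimes G_0$ has no homotopy above degree
$\delta$, and by Fact 2 its homology has width at most $6+\delta$. Projection to the top cell makes $H_*G_0$ a quotient of this
homology. This deals with $I_{-1}$ and its submodule $I_0$.

For a cyclotomic $\THH(\Z)$-module $M$, the subspace $\Phi(M)$ is a submodule of $H_*\TC(M)$. Indeed, the map defining it is
$\Lambda$-linear and commutes with Steenrod operations. By Theorem \ref{layers}, $E^0$ is, as a spectrum, the sum of $\TC(R/2)/2$
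and a $3$-connective spectrum, and $\Phi(L_0/2)$ lies in the homology of the first summand. By (D) that summand maps by an
equivalence to $\tau_{\leq\delta}E^0$. Hence the module map $\Phi(L_0/2)\to H_*(\tau_{\leq\delta}E^0)$ is injective, and
$\Phi(L_0/2)$ has width at most $6+\delta$ by Fact 2. By Theorem \ref{adams}, $I_1$ is a subquotient of $\Sigma^{-1}\Phi(L_0/2)$.
This proves Fact 3.

Let $d_1\colon E^j\to\Sigma G_{j+1}\to\Sigma E^{j+1}$ be the composite.

\fact{4} The complex $0\to\pi_*E^0\to\pi_{*-1}E^1\to\cdots$ given by $d_1$ is exact at $\pi_mE^j$ when $m>2j+6+\delta$.
\medskip

Let $\cH^j$ be the cohomology at $H_*E^j$ of the corresponding complex of homology modules. The derived exact couple of the tower
gives exact sequences
\[
I_{j-1}\longrightarrow\cH^j\longrightarrow\Sigma I_{j+1}.
\]
By Fact 3, every $\cH^j$ has width at most $6+\delta$. Each $E^j$ is the mod $2$ reduction of a $\Z$-module, so it is a sum of shifts
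of $\F_2$. Thus $H_*E^j$ is an injective comodule with primitives $\pi_*E^j$. By the hypercohomology spectral sequence, the cohomology
at $\pi_mE^j$ is filtered by subquotients of the groups $\Ext^{s,s+m}(\cH^{j-s})$ for $0\leq s\leq j$. These vanish by Fact 1.

\medskip
To finish, write $F_j$ for $F_j(R)/2$. By \eqref{KTC} and (D), the trace identifies the homotopy of the layers of this tower with
$\pi_*E^j$ in degrees $\geq2$, compatibly with $d_1$. Let $x\in\pi_nF_{k+1}$, with images $x_j\in\pi_nF_j$. Then $x_0=0$.

Suppose that $x_j=0$ for some $j\leq k-1$. Then $x_{j+1}$ is the boundary of a class $v\in\pi_{n+1}E^j$. Since $x_{j+1}$ lifts to
$F_{j+2}$, we have $d_1v=0$. Our hypothesis gives $n+1>2j+6+\delta$. So by Fact 4, $v$ is in the image of $d_1$ (and is zero if $j=0$).
Hence $v$ comes from $\pi_{n+1}F_j$, and its boundary $x_{j+1}$ is zero. By induction $x_k=0$.
\end{proof}

\section{Higher $K$-groups and Nil-groups of $\Z[C_2^r]$}

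Since $NK(\Z)=0$, the tower $F_k(\Z[y])$ is the direct sum of the towers $F_k(\Z)$ and $NK^{(k)}(\Z)$. In the following corollary,
$F_k$ is either $F_k(\Z)_{(2)}$ with $\delta=0$, or $NK^{(k)}(\Z)$ with $\delta=1$. We write $O_k$ for the cofiber of $F_{k+1}\to F_k$,
and $A[2]$ for the $2$-torsion subgroup of $A$.

\begin{corollary}\label{step}
Let $k\geq1$ and $n\geq2k+4+\delta$. Then $2\pi_nF_{k+1}\cong2\pi_nF_k$, and there is an exact sequence
\[
0\to(\pi_{n+1}F_k)/2\to\pi_{n+1}O_k\to(\pi_nF_{k+1})[2]\to0 .
\]
Consequently $2\pi_nF_k\cong2\pi_nF_1$ whenever $n\geq2k+2+\delta$.
\end{corollary}

\begin{proof}
By Theorem \ref{layers}(3), $\pi_*O_k$ is killed by $2$. So the image of $\pi_nF_{k+1}\to\pi_nF_k$ contains $2\pi_nF_k$, and its kernel
lies in $(\pi_nF_{k+1})[2]$. Theorem \ref{vanish} in degree $n$ gives the reverse of the first inclusion. Every element of order $2$ is the
Bockstein of a mod $2$ class, so Theorem \ref{vanish} in degree $n+1$ gives the reverse of the second. Therefore
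\[
2\pi_nF_{k+1}\cong\pi_nF_{k+1}/(\pi_nF_{k+1})[2]\cong2\pi_nF_k .
\]
The exact sequence comes from the long exact homotopy sequence, using the same description of the image in degree $n+1$.
\end{proof}

An abelian $2$-group $A$ of bounded exponent is a direct sum of cyclic groups, and $2A$ determines the summands of order at least $4$.

\subsection{The Nil-groups}

\begin{Thm}\label{nil}
For $r\geq1$ and $n\geq2r+3$ we have $NK_n(\Z[C_2^r])\cong\cN_n$.
\end{Thm}

\begin{proof}
By \eqref{split}, this group is a finite sum of groups $\pi_nNK^{(k)}(\Z)$ with $1\leq k\leq r$, and $k=1$ occurs. By \eqref{tower},
\eqref{KTC} and Theorem \ref{layers}(2), the group with $k=1$ is $\cN_n$. The others are countable, and by Corollary \ref{step} they are killed
by $2^{e(n)}$. Adding such a group to $\cN_n$ does not change its isomorphism type.
\end{proof}

\subsection{The $K$-groups}
Let $U_n$ be the sum of the cyclic summands of $W_n$ of order at least $4$. So $U_n=0$ for $n$ odd, and for $n$ even
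\[
U_n=\bigoplus_{m\text{ odd},\ m\leq n/4}\Z/2^{\lfloor\log_2(n/m)\rfloor}.
\]
Let $a(n,r)$ be the coefficient of $z^n$ in the Laurent expansion at $z=0$ of
\begin{align*}
&\frac{z(1+z^3)}{(1+z)^2(1-z^4)}\left[\frac{2^r}{(1-z)^r}-\Big(1-\frac1z\Big)^r\right]\\
&\quad-\frac{z(1+z^5)}{(1+z)(1+z^3)(1-z^4)}\left[\frac{1}{(1-z)^r}-\Big(1-\frac1z\Big)^r\right]
-\frac{(2^r-1)z^4}{(1-z^2)(1-z^8)} .
\end{align*}

\begin{Thm}\label{finite}
Let $r\geq1$ and $n\geq2r+2e(n)$. Then
\[
K_n(\Z[C_2^r])\cong K_n(\Z)\oplus\big(K_n(\Z,2\Z)\oplus U_n\big)^{2^r-1}\oplus(\Z/2)^{a(n,r)} .
\]
More precisely, for $1\leq k\leq r$ the group $\pi_nK^{(k)}(\Z)$ is the direct sum of $K_n(\Z,2\Z)$, of $U_n$, and of a finite elementary
abelian $2$-group.
\end{Thm}

\begin{proof}
Let $1\leq k\leq r$ and $e=e(n)$. By Theorem \ref{layers} and Quillen's finite generation theorem for $K_*(\Z)$, all groups involved are
finitely generated. So we may work one prime at a time. After inverting $2$, the layers $K^{(j)}(D)$ with $j\geq1$ vanish and $K(D)$ becomes
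$K(\F_2)$. Hence $\pi_nK^{(k)}(\Z)$ and $K_n(\Z,2\Z)$ agree away from $2$. From now on all spectra are $2$-completed, and $F_k=F_k(\Z)$.

\fact{1} $\pi_nK^{(k)}(\Z)\cong\pi_nK(\Z)\oplus\pi_nF_k$.
\medskip

Let $Q_0\leftarrow Q_1\leftarrow\cdots$ be a minimal Adams resolution of $Q_0=\tau_{\geq1}K(\Z)$. As in \eqref{HK}, $H_*Q_0$ is an extension of
$H_*(\tau_{\geq1}ko)$ by $H_*(\Sigma^3ku)$. The Adams chart of $\tau_{\geq1}ko$ is that of $ko$ in positive stems, with filtration lowered by one.
Hence $\Ext^{s,t}(H_*Q_0)=0$ for $t-s>2s+3$, and the cofiber of $Q_s\to Q_0$ has no homotopy above degree $2s+1$. Take $s=e+k-1$. Then $n\geq2s+2$,
so $Q_s\to K(\Z)$ is an isomorphism on $\pi_n$ and $\pi_{n+1}$.

Let $Q_j'$ be the $(n+1)$-skeleton of a minimal cell structure on $Q_j$, and take the maps of the resolution to be cellular. Since
$H_*Q_j'\to H_*Q_j$ is injective, the maps $Q_{j+1}'\to Q_j'$ are zero in homology. The map $Q_s'\to K(\Z)$ is bijective on $\pi_n$ and onto on
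$\pi_{n+1}$. It therefore suffices to lift it to $K^{(k)}(\Z)$.

The spectrum $K(D)$ is a module over $K(\F_2)=\Z_2$, so it is a product of Eilenberg--Mac\,Lane spectra. Thus the composite $Q_0'\to K(\Z)\to K(D)$ is
a family of cohomology classes of degrees $j\leq n+1$, with coefficients in the groups $W_{j-1}$. These groups are killed by $2^e$. Pulling back along
a map which is zero in mod $2$ homology turns a class with coefficients in $A$ into one that comes from $2A$. So the classes vanish on $Q_e'$, and
$Q_e'\to K(\Z)$ lifts to $K^{(1)}(\Z)$ by \eqref{tower}. Each further layer is a sum of shifts of $\F_2$. So, one step at a time, $Q_{e+j-1}'$ lifts to
$K^{(j)}(\Z)$. The case $j=k$ proves Fact 1.

\fact{2} For $n\geq2k+2$, the group $\pi_nF_k$ is the sum of $U_n$ and an elementary abelian $2$-group. Its number of cyclic summands is the coefficient
of $z^n$ in the series $B_k$ defined by $B_0=0$ and $zB_{k+1}=P_k-B_k$.
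\medskip

For $k=1$ we have $\pi_nF_1=W_n$ and $B_1=P_0/z$, so the claim holds. The inductive step is Corollary \ref{step}. Indeed, the groups are finite, so the outer
terms of its exact sequence have dimensions equal to the numbers of cyclic summands of $\pi_{n+1}F_k$ and $\pi_nF_{k+1}$. The middle term is given by Theorem
\ref{layers}(3).

\medskip
Facts 1 and 2 prove the second assertion of the theorem. For the first, write \eqref{Pk} as $P_k=\alpha\xi^k-\beta\eta^k$, where $\xi=(1+z)/(1-z)$ and
$\eta=z/(1-z)$. The recursion has the solution
\[
B_k=\frac{\alpha}{1+z\xi}\big(\xi^k-(-z)^{-k}\big)-\frac{\beta}{1+z\eta}\big(\eta^k-(-z)^{-k}\big).
\]
By \eqref{split} we must form $\sum_k\binom rkB_k$. The binomial theorem gives the first two terms in the definition of $a(n,r)$. The third term removes the
cyclic summands of the $2^r-1$ copies of $U_n$.
\end{proof}

\noindent{\it Remark:} The pole at $z=1$ shows that $a(n,r)\sim(2^r-1)n^r/(8\,r!)$ for fixed $r\geq2$. So the number of summands of order $2$ grows like $n^r$,
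while the number of larger $2$-primary summands grows only linearly.

\section{The two terms of the splitting for right-angled groups}

Let $\Gamma$ be a word hyperbolic right-angled Coxeter group. Let $c$ be the number of cliques of its graph, counting the empty one, and let $r$ be the size of
the largest clique.

\subsection{The proper part}
By Section 2.1, $H_*^\Gamma(E_{\fin}\Gamma;\mathbf K_\Z)$ is the homotopy of the homotopy colimit of $\sigma\mapsto K(\Z\Gamma_\sigma)$. By \eqref{split}, this
diagram is a direct sum over cliques $\tau$. The summand for $\tau$ is constant on the cliques containing $\tau$ and zero elsewhere. Those cliques form a poset
with a least element, so
\begin{equation}\label{proper}
H_n^\Gamma(E_{\fin}\Gamma;\mathbf K_\Z)\cong\bigoplus_\tau\pi_nK^{(|\tau|)}(\Z).
\end{equation}
This decomposition is due to Kasprowski, Li and L\"uck \cite{KLL}.

\subsection{The virtually cyclic part}
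Every finite subgroup of $\Gamma$ injects into the abelianization of $\Gamma$, so it is elementary abelian and central in its normalizer. Let $V$ be an infinite
virtually cyclic subgroup, with maximal finite normal subgroup $G\cong C_2^k$. Either $V\cong G\times\Z$, or $V$ is an amalgam over $G$ of two elementary abelian
groups containing $G$ with index two, in which case $V\cong G\times D_\infty$. By Section 2.4, the term of \eqref{FJ} belonging to $V$ consists of one or two copies
of $NK_n(\Z[C_2^k])$, with $k\leq r$.

If $\Gamma$ is a free product of finite groups, then always $k=0$, and $K_n(\Z\Gamma)$ is given by \eqref{proper} and Theorem \ref{finite}. In all other cases we
have the following.

\begin{Thm}\label{coxeter}
Let $\Gamma$ be a word hyperbolic right-angled Coxeter group which is not a free product of finite groups. If $n\geq2r+2e(n)$, then
\[
K_n(\Z\Gamma)\cong K_n(\Z)\oplus K_n(\Z,2\Z)^{c-1}\oplus\cN_n .
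\]
\end{Thm}

\begin{proof}
The graph is not a disjoint union of complete graphs. So some generator $g$ commutes with two generators $g'$, $g''$ which do not commute with each other. The
group $\langle g,g'g''\rangle\cong C_2\times\Z$ lies in a maximal virtually cyclic subgroup, and this subgroup has $k\geq1$.

The hypothesis forces $n\geq6$, hence $n\geq2r+4$. By Theorem \ref{nil}, the second term of \eqref{FJ} is a nonempty countable sum of copies of $\cN_n$, so it is
isomorphic to $\cN_n$. By \eqref{proper} and Theorem \ref{finite}, the first term is the sum of $K_n(\Z)\oplus K_n(\Z,2\Z)^{c-1}$ and a finite group killed by
$2^{e(n)}$. This finite group is absorbed by $\cN_n$.
\end{proof}

\section{Appendix: two examples}

\begin{example}
The first groups $K_n(\Z[C_2\times C_2])_{(2)}$ in the range of Theorem \ref{finite} are
\[
\begin{array}{c|l}
n&K_n(\Z[C_2\times C_2])_{(2)}\\ \hline
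10&(\Z/8)^3\oplus(\Z/2)^{34}\\
11&(\Z/16)^4\oplus(\Z/2)^{21}\\
12&(\Z/8)^3\oplus(\Z/4)^3\oplus(\Z/2)^{37}\\
13&\Z_{(2)}^4\oplus(\Z/2)^{29}\\
14&(\Z/8)^3\oplus(\Z/4)^3\oplus(\Z/2)^{50}\\
15&(\Z/32)^4\oplus(\Z/2)^{40}
\end{array}
\]
\end{example}

\begin{proof}
For $r=2$ the theorem applies when $n\geq10$. The recursion gives
\[
B_1=\frac{z^2}{(1-z^2)(1-z^4)},\qquad B_2=\frac{1-z+z^2+3z^3+z^4+z^5}{(1-z^2)^2(1-z^4)} .
\]
In degrees $10,\dots,15$ the coefficients of $2B_1+B_2$ are $33,21,43,29,56,40$. We have $U_{10}=\Z/8$ and $U_{12}=U_{14}=\Z/8\oplus\Z/4$. The groups
$K_n(\Z)_{(2)}$ in these degrees are $\Z/2$, $\Z/16$, $0$, $\Z_{(2)}$, $0$, $\Z/32$ \cite{RW}.
\end{proof}

\begin{example}
Let $P$ be a compact right-angled hyperbolic polytope. Then
\[
K_n(\Z\Gamma_P)\cong K_n(\Z)\oplus K_n(\Z,2\Z)^{c-1}\oplus\cN_n
\]
in each of the following cases:
\begin{enumerate}
\item $P\subset\mH^2$ has $f$ sides, $c=2f+1$, and $n\geq10$;
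\item $P\subset\mH^3$ has $f$ faces, $c=6f-9$, and $n\geq12$;
\item $P\subset\mH^4$ is the $120$-cell, $c=2641$, and $n\geq14$.
\end{enumerate}
For instance, the right-angled dodecahedron has
\[
K_{15}(\Z\Gamma_P)_{(2)}\cong(\Z/32)^{63}\oplus\bigoplus_\infty(\Z/2\oplus\Z/4\oplus\Z/8).
\]
\end{example}

\begin{proof}
These groups are one-ended, so Theorem \ref{coxeter} applies, with $r$ the dimension of $P$ and $c$ its total number of nonempty faces. In dimension three, $P$ is
simple, so it has $3f-6$ edges and $2f-4$ vertices. For the $120$-cell, $c=1+120+720+1200+600$.
\end{proof}

\end{document}
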